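\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Killip--Simon class, wave operators]{CMV matrices with asymptotically constant modulus of coefficients. Killip--Simon class, wave operators}
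\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peherstorfer, Volberg and Yuditskii constructed a stationary scattering representation for CMV matrices on an arc under the Szeg\H o and Blaschke conditions. We extend its absolutely continuous part to all square summable perturbations and solve the time-dependent problem. The main results are: 1) For every square summable perturbation, modified wave operators exist and are complete. The modifier is explicit, and consists of Dollard's linear phase and a new quadratic one. 2) The quadratic phase cannot be omitted: the usual wave operators may fail to exist in the Szeg\H o--Blaschke class. We give a necessary and sufficient condition for their existence, and show that they always exist in the Ces\`aro sense. The same results hold for Jacobi matrices and Schr\"odinger operators. This settles the endpoint $p=2$ of the theorem of Christ and Kiselev, and shows that the logarithmic condition of Denisov and Young is sharp.
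\end{abstract}

\maketitle

\section{Introduction}

\subsection{Does an absolutely continuous state move like a free one?}
In \cite[Theorems 1.10, 1.15]{PVY} it is proved that a two-sided CMV matrix of the Szeg\H o over Blaschke class on an arc has generalized eigenvectors with free asymptotics in $L^2$, and that they diagonalize the matrix. It is natural to expect that wave operators exist in this class as well.

For trace class perturbations this is the Kato--Birman theorem. For quantum walks, including a class of long range ones, see \cite{Su,Wa}. If the free motion has no dispersion, as for Dirac operators and for CMV matrices on the whole circle, square summability or the Szeg\H o condition is enough \cite{D04,B}, \cite[Theorem 10.7.9]{S}. In the presence of dispersion less is known. Christ and Kiselev \cite{CK} proved that Dollard's modified wave operators exist for Schr\"odinger operators with potentials in $L^p$, $p<2$. For $p>2$ the absolutely continuous spectrum may be empty \cite{KLS}. At $p=2$ the known results \cite{D09,DM,DY} require additional logarithmic decay. The most recent one is the following.

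\begin{theorem}[\cite{DY}]\label{tDY}
Let $J$ be a one-sided Jacobi matrix whose spectral measure is supported on the spectrum of the free matrix $J_0$ and satisfies the Szeg\H o condition. Let $\gamma_n$ be the Verblunsky coefficients assigned to it by the Szeg\H o map. If $\log N\sum_{n=N}^{2N}\gamma_n^2\to0$, then the wave operators for $J,J_0$ exist and are complete.
\end{theorem}

In this paper we describe the motion for all square summable perturbations.

\subsection{CMV matrices with constant coefficients}
For $|a_n|<1$, $n\in\bbZ$, put $\rho_n=\sqrt{1-|a_n|^2}$, and let
$$
A_n=\begin{bmatrix}\bar a_n&\rho_n\\ \rho_n&-a_n\end{bmatrix}
$$
act on the coordinates $n,n+1$ of $l^2(\bbZ)$. The CMV matrix is $\fA=\fA_0\fA_1$, where $\fA_0=\bigoplus A_{2n}$ and $\fA_1=\bigoplus A_{2n+1}$.

Fix $0<a<1$ and $\rho=\sqrt{1-a^2}$, and let $\fA_a$ correspond to $a_n\equiv a$. For $k\in(-\pi,\pi)$ put
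$$
\omega(k)=2\arccos(\rho\cos k),\quad s(k)=\frac{\omega'(k)}2,\quad
\fe(n,k)=e^{ikn}\begin{cases}\sqrt{1+s(k)},&n\text{ even},\\ i\sqrt{1-s(k)},&n\text{ odd}.\end{cases}
$$
The map $u\mapsto\hat u(k)=\sum u(n)\overline{\fe(n,k)}$ is unitary from $l^2(\bbZ)$ onto $L^2=L^2((-\pi,\pi),\frac{dk}{2\pi})$, and it turns $\fA_a$ into multiplication by $e^{i\omega}$. We identify the two spaces in this way. The spectrum of $\fA_a$ is the arc $E=\{e^{i\omega(k)}:0\le k\le\pi\}$. Note that $\omega'>0$ on $(0,\pi)$, and $\omega''$ vanishes there only at $\pi/2$.

\subsection{Killip--Simon class and the direct scattering}
\begin{definition}
We write $\fA\in\fA_{KS}(E)$ if $\sum\{(|a_n|-a)^2+|a_{n+1}-a_n|^2\}<\infty$.
\end{definition}

Let $a_n=|a_n|e^{ic_n}$ with $-\pi<c_{n+1}-c_n\le\pi$. The definition means that
$$
V_n=(\alpha_n,\beta_n):=\big(|a_n|-a,\ \tfrac12(c_{n+1}-c_n)\big)
$$
is square summable. Let $\cD$ be the diagonal matrix with entries $e^{ic_n/2}$ for odd $n$ and $e^{-ic_n/2}$ for even $n$. We work with the unitarily equivalent matrix $\tilde\fA=\cD^*\fA\cD$. If all $a_n>0$, then $\tilde\fA=\fA$.

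The class $\fA_{SB}(E)$ of \cite{PVY} consists of the matrices whose spectrum is absolutely continuous on $E$ with a Szeg\H o density, and is discrete outside $E$ with the Blaschke condition.

\begin{proposition}\label{pSB}
$\fA_{SB}(E)\subset\fA_{KS}(E)$. For $\fA\in\fA_{SB}(E)$ the series $\sum V_n$ converges at both ends.
\end{proposition}

For $0<k<\pi$ put
\begin{equation}\label{munu}
\mu_n=\frac{\beta_n}{s}-\frac{a\,\alpha_n}{\rho^2}\cot k,\qquad
\nu_n=\frac{ie^{-ik}}{s}\Big(\beta_n\sqrt{1-s^2}\,e^{-ik}-\frac{\alpha_n}\rho\Big).
\end{equation}
Let $B(n)$ be the interval of integers $[0,n)$ for $n\ge0$, and $[n,0)$ for $n<0$. Define
\begin{equation}\label{theta}
\begin{split}
\Theta_1(n,k)&=\sgn n\sum_{j\in B(n)}\mu_j(k),\\
\Theta_2(n,k)&=-\sgn n\ \Im\sum_{j<j',\ j,j'\in B(n)}\nu_j(k)\overline{\nu_{j'}(k)}\,e^{2ik(j'-j)},
\end{split}
\end{equation}
and extend both as odd functions of $k$. Put $\tilde\fe(n,k)=e^{i\Theta_1(n,k)}\fe(n,k)$.

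\begin{theorem}\label{tstat}
Let $\fA\in\fA_{KS}(E)$. For a.e.\ $k$ there are solutions $\psi_\pm(\cdot,k)$ of $\tilde\fA\psi=e^{i\omega(k)}\psi$ and coefficients with $|T_\pm|^2+|R_\pm|^2=1$ such that
\begin{equation}\label{asym}
\psi_\pm(n,k)=o(1)+\begin{cases}\tilde\fe(n,k)+R_\pm(k)\tilde\fe(n,-k),&\pm nk>0,\\ T_\pm(k)\tilde\fe(n,k),&\pm nk<0,\end{cases}
\end{equation}
in $L^2$ as $|n|\to\infty$. The maps $\cF_\pm u=\sum u(n)\overline{\psi_\pm(n,\cdot)}$ vanish on the singular subspace of $\tilde\fA$, take its absolutely continuous subspace unitarily onto $L^2$, and satisfy $\cF_\pm\tilde\fA=e^{i\omega}\cF_\pm$.
\end{theorem}

In $\fA_{SB}(E)$ the phase $\Theta_1$ converges, and \eqref{asym} takes the form found in \cite{PVY}. Here the Szeg\H o and Blaschke conditions are dropped, and singular spectrum on $E$ is allowed. For related asymptotics in the Jacobi case see \cite{DS}. We do not treat the eigenvalue part of the representation in \cite{PVY}, or the inverse problem.

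\subsection{Main results}
Put $U(t)=\tilde\fA^{-t}$ and $U_0(t)=e^{-it\omega}$. A free particle with momentum $k$ is at time $t$ near the site $n_t(k)=\lfloor t\omega'(k)\rfloor$. We will see that $\Theta_2(n,k)$ has limits $\Theta_2(\pm\infty,k)$ in measure. Put
$$
\Theta_t(k)=\Theta_1(n_t(k),k),\qquad Q_t(k)=\Theta_2(n_t(k),k)-\Theta_2(\sgn(tk)\infty,k).
$$
The first function is Dollard's phase. The second need not tend to zero, because the site $n_t(k)$ depends on $k$.

\begin{theorem}\label{tmain}
For every $\fA\in\fA_{KS}(E)$,
$$
W_t:=U(-t)U_0(t)\,e^{i(\Theta_t+Q_t)}\longrightarrow\cF_\pm^*\quad\text{strongly as }t\to\pm\infty.
$$
Thus these modified wave operators exist and are complete.
\end{theorem}

Let $W^1_t=U(-t)U_0(t)e^{i\Theta_t}$. If $\sum V_n$ converges at both ends, then $\Theta_t$ converges pointwise, and $W_t^1$ has a strong limit if and only if $U(-t)U_0(t)$ has one.

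\begin{theorem}\label{tdol}
Let $\fA\in\fA_{KS}(E)$, and consider either of the limits $t\to\pm\infty$.
\begin{itemize}
\item[(a)] For all $h\in L^2$, $\ \frac1N\sum_{0<\pm t\le N}\|W^1_th-\cF_\pm^*h\|\to0$.
\item[(b)] $W_t^1$ converges strongly if and only if $e^{iQ_t}\to1$ in measure. The limit is then $\cF_\pm^*$.
\item[(c)] This is the case if $\log N\sum_{N\le|n|\le2N}|V_n|^2\to0$.
\end{itemize}
\end{theorem}

Zero in (c) cannot be replaced by any positive bound for the upper limit.

\begin{theorem}\label{tex}
For every $\eps>0$ there is $\fA\in\fA_{SB}(E)$ with $a_n>0$, $a_n=a$ for $n<2$, and $|a_n-a|\le\eps(n\log n)^{-1/2}$ for $n\ge2$, such that $\fA^t\fA_a^{-t}$ has no strong limit as $t\to+\infty$.
\end{theorem}

The proofs use only a few properties of the transfer matrices, and so apply to other operators.

\begin{theorem}\label{tJS}
Theorems \ref{tmain} and \ref{tdol} hold, with real time, for Jacobi matrices on $\bbZ$ that are Hilbert--Schmidt perturbations of the free one. They also hold for $-d^2/dx^2+V$ with any real $V\in L^2(\bbR)$, where
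\begin{equation}\label{schr}
\Theta_1(x,k)=-\frac1{2k}\int_0^xV,\qquad
\Theta_2(x,k)=-\frac{\sgn x}{4k^2}\iint V(x')V(x'')\sin2k(x''-x').
\end{equation}
The double integral is over $x'<x''$ lying between $0$ and $x$, and the classical position is $x=2kt$. In both settings there are square summable, conditionally summable perturbations for which neither the usual nor Dollard's wave operators exist. Moreover, Theorem \ref{tDY} is false if its logarithmic condition is replaced by $|\gamma_n|\le\eps(n\log n)^{-1/2}$, $n\ge2$, for any $\eps>0$.
\end{theorem}

Several ideas come from earlier work. The positivity of the logarithm of the inverse transmission coefficient, and its local use, go back to Deift and Killip \cite{DK,K}. Wave packets of length $\sqrt t$ are used in \cite{DY}. The passage from an interior point to the boundary in \eqref{pois} is related to the local entropy bounds of \cite{BD,BN}. The example uses the mechanism by which Denisov \cite{D26a,D26b} disproved the strong nonlinear Carleson conjecture: small bumps, ordered by frequency, pile up a logarithmic phase. We place them on the classical trajectory. The main new step is Proposition \ref{ptraj}, which shows that along the trajectory the whole nonlinear phase is given by its quadratic term.

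\section{Transfer matrices}\label{s2}

Let $w=e^{i\omega(k)/2}$, $0<k<\pi$, and $\sigma_3=\diag(1,-1)$. Given a solution of $\fA f=w^2f$, put $f'=w^{-1}\fA_1f$. Let $y_n=(f_n,f'_n)$ for odd $n$ and $y_n=(f'_n,f_n)$ for even $n$. The equation becomes
$$
A_n(y_{n,1},y_{n+1,2})^T=w\,(y_{n,2},y_{n+1,1})^T .
$$
The passage to $\tilde\fA$ multiplies $y_n$ by $e^{-ic_n\sigma_3/2}$. After it, $y_{n+1}=\Gamma_ny_n$ with
$$
\Gamma_n=e^{-i\beta_n\sigma_3}\begin{bmatrix}w^{-1}&0\\0&1\end{bmatrix}
\frac1{\rho_n}\begin{bmatrix}1&-|a_n|\\-|a_n|&1\end{bmatrix}\begin{bmatrix}1&0\\0&w\end{bmatrix}.
$$
Put
$$
S=\begin{bmatrix}i\sqrt{1-s}&i\sqrt{1+s}\\ \sqrt{1+s}&\sqrt{1-s}\end{bmatrix},\qquad [y,y]=|y_1|^2-|y_2|^2 .
$$
These functions of $k$ are analytic near $(0,\pi)$. Write $\nu^*(k)=\overline{\nu(\bar k)}$. Sections \ref{s3}--\ref{s6} use only the following five properties.

\begin{itemize}
\item[(P1)] $\det\Gamma_n=1$. The functions $\mu_n,\nu_n$ are $O(|V_n|)$, $\mu_n$ is real for real $k$, and for small $V_n$, locally uniformly in complex $k$,
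$$
S^{-1}\Gamma_nS=e^{ik\sigma_3}\Big(I+\begin{bmatrix}i\mu_n&\nu_n\\ \nu_n^*&-i\mu_n\end{bmatrix}+O(|V_n|^2)\Big).
$$
\item[(P2)] $[\Gamma_ny,\Gamma_ny]\ge[y,y]$ for small $\Im k\ge0$. For real $k$ there is equality, and $[SY,SY]=\omega'(k)(|Y_2|^2-|Y_1|^2)$.
\item[(P3)] If $y_n=Se^{ikn\sigma_3}Z_n$, the corresponding generalized eigenvector equals $Z_{n,1}\fe(n,k)+Z_{n,2}\fe(n,-k)$.
\item[(P4)] For each $k_0\in(0,\pi)$ there are self-adjoint $H,H_0$, obtained by applying the same function to the perturbed and the free operator, such that $\|(H-H_0)u\|_2\le C\|u\|_\infty$, and the symbol $\lambda(k)$ of $H_0$ is smooth with $\lambda'(k_0)\ne0$.
\item[(P5)] The perturbed operator has spectral multiplicity at most two, and the same essential spectrum as the free one.
\end{itemize}

To check them, use $s\sin\frac\omega2=\rho\sin k$ and $\sqrt{1-s^2}\sin\frac\omega2=a$. These give $\Gamma S=Se^{ik\sigma_3}$ for the free matrix $\Gamma$. The linear part of $\Gamma^{-1}\Gamma_n$ is
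$$
-i\beta_n\Gamma^{-1}\sigma_3\Gamma-\frac{\alpha_n}{\rho^2}\begin{bmatrix}0&w\\w^{-1}&0\end{bmatrix},
$$
and conjugation by $S$ gives (P1) with \eqref{munu}. For $|w|\le1$ no factor of $\Gamma_n$ decreases the form, which gives (P2). Property (P3) follows from the definition of $S$. Next, $\tilde\fA=(\cD^*\fA_0\cD^*)(\cD\fA_1\cD)$, and the blocks of the two factors are
$$
\begin{bmatrix}|a_n|&\rho_ne^{-i\beta_n}\\ \rho_ne^{-i\beta_n}&-|a_n|e^{-2i\beta_n}\end{bmatrix}.
$$
So $\tilde\fA-\fA_a$ is a banded Hilbert--Schmidt matrix, and (P4) holds with $H=\Re(e^{ic}\tilde\fA)$ for a suitable $c$. Finally, (P5) follows from Weyl's theorem and the fact that the sites $-1,0$ span a cyclic subspace.

\section{Transmission through a finite interval}\label{s3}

Fix a compact interval $K\subset(0,\pi)$, a slightly larger interval $K'$, and a small $y_0>0$. Put $\cR=K'+i[0,y_0]$ and $\cR_0=K+i[0,y_0/2]$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $K$, $a$ and $\|V\|_2$. For an interval of integers $B=[l,n)$ put $m_B=\sum_B|V_j|^2$ and
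$$
M=S^{-1}\Gamma_{n-1}\cdots\Gamma_lS,\qquad \tau_B=\frac1{M_{22}},\quad r_B=\frac{M_{12}}{M_{22}},\quad \tilde r_B=\frac{M_{21}}{M_{22}}.
$$
By (P2), $M\in SU(1,1)$ for real $k$. For $z\in\cR$ we have $[SY,SY]=\omega'(\Re z)(|Y_2|^2-|Y_1|^2)+O(y_0|Y|^2)$. The cone $[y,y]\ge0$ is invariant under $\Gamma_j$, and the opposite cone under $\Gamma_j^{-1}$. Apply this to the second column of $M$ and the first column of $M^{-1}$. For small $y_0$ we obtain
\begin{equation}\label{cone}
M_{22}\neq0,\qquad |r_B|\le2,\qquad|\tilde r_B|\le2\qquad\text{in }\cR .
\end{equation}
If $B'$ immediately follows $B$, and $\Delta=1+r_B\tilde r_{B'}$, matrix multiplication gives
\begin{equation}\label{comp}
\tau_{B\cup B'}=\frac{\tau_B\tau_{B'}}\Delta,\quad
r_{B\cup B'}=r_{B'}+\frac{\tau_{B'}^2r_B}\Delta,\quad
\tilde r_{B\cup B'}=\tilde r_B+\frac{\tau_B^2\tilde r_{B'}}\Delta .
\end{equation}

Let $B$ lie in $\{|j|\ge l_0\}$, with $l_0$ so large that the $V_j$ are small. Put $\varrho_j=r_{[l,j)}$ and, with principal logarithms,
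\begin{equation}\label{g}
g_B=\sum_{j\in B}\Big(\log\frac{e^{iz}}{\tau_{\{j\}}}+i\mu_j\Big)+\sum_{j\in B}\log(1+\varrho_j\tilde r_{\{j\}}).
\end{equation}
Then $1/\tau_B=\exp(-iz|B|-i\sum_B\mu_j+g_B)$. The Born approximations of $r_B,\tilde r_B,g_B$, defined for any $B$, are
\begin{gather*}
r^0_B=\sum_B\nu_je^{2iz(n-j)},\qquad \tilde r^0_B=\sum_B\nu_j^*e^{2iz(j-l)},\\
g^0_B=\sum_{j<j'}\nu_j\nu^*_{j'}e^{2iz(j'-j)}+\frac12\sum_B\nu_j\nu_j^* .
\end{gather*}
Thus $\Theta_2(n,k)=-\sgn n\,\Im g^0_{B(n)}(k)$. For adjacent intervals,
\begin{equation}\label{comp0}
g^0_{B\cup B'}=g^0_B+g^0_{B'}+r^0_B\tilde r^0_{B'},\qquad r^0_{B\cup B'}=r^0_{B'}+e^{2iz|B'|}r^0_B .
\end{equation}
On the real axis $\Re g_B=\log|M_{22}|$, and
\begin{equation}\label{pos}
|r_B|^2=|\tilde r_B|^2\le2\Re g_B,\qquad |r^0_B|^2=|\tilde r^0_B|^2=2\Re g^0_B .
\end{equation}

\begin{lemma}\label{lric}
Let $z\in\cR$, $y=\Im z>0$ and $m=m_B$. Then $r_B,\tilde r_B,r_B^0,\tilde r_B^0$ are $O((m/y)^{1/2})$, and $g_B,g_B^0$ are $O(m/y)$. Moreover,
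$$
g_B-g_B^0=F_B+O(m),\qquad |F_B|\lesssim(m/y)^{3/2},
$$
where $F_B$ is analytic in a neighbourhood of $\cR$.
\end{lemma}

\begin{proof}
By (P1), \eqref{cone} and \eqref{comp},
$$
\varrho_{j+1}=e^{2iz}(\varrho_j+\nu_j)+O(|V_j||\varrho_j|+|V_j|^2).
$$
In particular $|\varrho_{j+1}|\le e^{-2y}|\varrho_j|+C|V_j|$. The Cauchy--Schwarz and Young inequalities give $\sup|\varrho_j|\lesssim(m/y)^{1/2}$ and $\|\varrho\|_{l^2(B)}\lesssim m^{1/2}/y$. The same bounds hold for $\varrho^0_j=r^0_{[l,j)}$, which solves the recursion without the error term. The backward recursion gives the bounds for $\tilde r_B$ and $\tilde r_B^0$.

The error term has $l^2$ norm $O(my^{-1/2})$, so $\|\varrho-\varrho^0\|_{l^2(B)}\lesssim my^{-3/2}$. The first sum in \eqref{g} is $O(m)$, and
$$
\log(1+\varrho_j\tilde r_{\{j\}})=\nu_j^*\varrho_j+O(|V_j|^2|\varrho_j|),\qquad g^0_B=\sum\nu_j^*\varrho^0_j+O(m).
$$
The remaining claims follow, with $F_B=\sum\{\log(1+\varrho_j\tilde r_{\{j\}})-\nu_j^*\varrho_j^0\}$.
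\end{proof}

Fix a smooth function $\chi$ supported inside $K'+i(-y_0,y_0)$ and equal to $1$ near $K+i[-y_0/2,y_0/2]$, such that $0\le\chi\le1$ on $\bbR$ and $|\bar\partial\chi(x+iy)|\lesssim|y|$. For a real measure $\sigma$ put
$$
\cC\sigma(z)=\frac1{\pi i}\int\frac{d\sigma(\xi)}{\xi-z}.
$$
Its real part is the Poisson integral of $\sigma$. On horizontal lines, uniformly in their height, $\cC$ is of weak type $(1,1)$ and is bounded in $L^2$.

\begin{lemma}\label{lher}
Let $G$ be $g_B$ or $g_B^0$, and $d\sigma=\chi\Re G\,d\xi$. Then $\sigma\ge0$, $\|\sigma\|\lesssim m_B$, and
\begin{equation}\label{herg}
G=\cC\sigma+O(m_B)\quad\text{in }\cR_0 .
\end{equation}
For $0\le y\le y_0/2$, and $r$ any of $r_B,\tilde r_B,r_B^0,\tilde r_B^0$,
\begin{equation}\label{line}
\int_K(|\Re G|+|r|^2)(x+iy)\,dx\lesssim m_B,\qquad |\{k\in K:|G(k)|>\eps\}|\lesssim m_B/\eps .
\end{equation}
\end{lemma}

\begin{proof}
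By Lemma \ref{lric}, $|G\,\bar\partial\chi|\lesssim m_B$. Green's formula gives $\int_\bbR\chi G=O(m_B)$, and \eqref{pos} gives the claims on $\sigma$. The Cauchy--Pompeiu formula in the upper half-plane, at the points $z$ and $\bar z$, reads
$$
G(z)=\frac1{2\pi i}\int\frac{\chi G\,d\xi}{\xi-z}+O(m_B),\qquad 0=\frac1{2\pi i}\int\frac{\chi G\,d\xi}{\xi-\bar z}+O(m_B).
$$
Subtracting the conjugate of the second identity from the first, we get \eqref{herg}, and hence the estimates for $G$. In the same way $r$ is the Cauchy integral of $\chi r$ plus $O(m_B^{1/2})$. By \eqref{pos}, $\int|\chi r|^2\lesssim m_B$.
\end{proof}

Define $\cZ_n(k)\in SU(1,1)$ by $Z_n=\cZ_nZ_0$, with $Z_n$ as in (P3). Put $\tilde\cZ_n=e^{-i\Theta_1(n,k)\sigma_3}\cZ_n$. If $l<n$ lie far out on the same side of the origin, then
\begin{equation}\label{P}
\tilde\cZ_n=P_{l,n}\tilde\cZ_l,\qquad P_{l,n}\in SU(1,1),\qquad (P_{l,n})_{22}=e^{g_{[l,n)}} .
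\end{equation}

\begin{proposition}\label{plim}
As $n\to\pm\infty$, $\tilde\cZ_n$ and $\Theta_2(n,\cdot)$ converge in measure on $(0,\pi)$. We denote the limits by $\cZ_\pm$ and $\Theta_2(\pm\infty,\cdot)$.
\end{proposition}

\begin{proof}
By \eqref{line} and \eqref{P}, the matrices $\tilde\cZ_n$ are bounded in measure on $K$, and $P_{l,n}\to I$ in measure as $l,n\to\pm\infty$. By \eqref{comp0} and \eqref{line}, $g^0_{B(n)}$ is also a Cauchy sequence in measure.
\end{proof}

\section{The phase along the classical trajectory}\label{s4}

In the next lemma the number of summands depends monotonically on the point. This is why no logarithm is lost.

\begin{lemma}\label{lstop}
Let $B$ run over finitely many disjoint intervals in $\{|j|\ge l_0\}$, and put $m=\sum m_B$. Let $J_B\subset K$ be intervals, each having an endpoint in common with $K$. Then for $0<\delta\le y_0/2$ and $\eps>0$,
$$
\Big|\Big\{x\in K:\Big|\sum_B\ind_{J_B}(x)(g_B-g_B^0)(x+i\delta)\Big|>\eps\Big\}\Big|\lesssim m+m/\eps .
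$$
\end{lemma}

\begin{proof}
We may replace $g_B-g_B^0$ by $F_B$. Taking differences, we may assume that $J_B=\{x\in K:x>x_B\}$ with $x_B\in K$. By Lemmas \ref{lric} and \ref{lher}, $\int\chi|\Re F_B|\lesssim m_B$.

Put $G=\chi F_B$, $z=x+i\delta$ and $D=|x-x_B|$. Apply the Cauchy--Pompeiu formula in the quadrant $\{\Re\zeta>x_B,\ \Im\zeta>0\}$ at $z'=z$ and at $z'=\bar z$. Up to $O(m_B^{3/2})$, the expression
$$
\frac1{2\pi i}\int_{x_B}^\infty\frac{G(\xi)\,d\xi}{\xi-z'}-\frac1{2\pi}\int_0^\infty\frac{G(x_B+iy)\,dy}{x_B+iy-z'}
$$
equals $\ind_{J_B}(x)F_B(z)$ in the first case and $0$ in the second. In both cases
$$
\Big|\frac1{x_B+iy-z'}-\frac1{x_B-z'}\Big|\le\min\Big(\frac2D,\frac y{D^2}\Big).
$$
Since $|G|\lesssim(m_B/y)^{3/2}$, the second integral is
$$
\frac{\kappa}{x_B-z'}+O\big((m_B/D)^{3/2}\big),\qquad \kappa=\int_0^\infty G(x_B+iy)\,dy .
$$
Subtract the conjugate of the second identity from the first. This gives
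$$
\ind_{J_B}(x)F_B(z)=\cC\sigma_B(z)+O\big((m_B/D)^{3/2}\big),
$$
where $\sigma_B$ is the measure $\ind_{\xi>x_B}\Re G\,d\xi$ plus the mass $\Im\kappa$ at $x_B$. Green's formula in the quadrant gives $\int_{x_B}^\infty G\,d\xi-i\kappa=O(m_B^{3/2})$. Its real part shows that $|\Im\kappa|\lesssim m_B$. Hence $\|\sigma_B\|\lesssim m_B$.

Apply the weak type inequality to $\cC(\sum\sigma_B)$. Outside the set $\bigcup\{|x-x_B|<m_B\}$, of measure at most $2m$, the sum of the error terms has integral $O(m)$.
\end{proof}

From now on $\pi/2\notin K$ and $\delta=|t|^{-1/2}$. Consider the intervals $I_j=[j\delta,(j+1)\delta)$ contained in $K$; they cover $K$ up to measure $2\delta$. Since $V\in l^2$, we have $\delta\sum_{|n|\le C|t|}|V_n|\to0$. As $|\omega''|$ is bounded below on $K$, for each fixed $R\ge1$
\begin{equation}\label{eta}
\eta_t(k):=\sum_{|n-n_t(k)|\le R/\delta}|V_n|\quad\text{satisfies}\quad\int_K\eta_t\lesssim R\delta\sum_{|n|\le C|t|}|V_n|\to0 .
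\end{equation}

\begin{proposition}\label{ptraj}
As $t\to\pm\infty$, the following holds in measure on $K$.
\begin{itemize}
\item[(i)] $e^{-i(\Theta_t+Q_t)\sigma_3}\cZ_{n_t(k)}(k)\to\cZ_\pm(k)$.
\item[(ii)] $e^{i(\Theta_t+Q_t)}$ differs by $o(1)$ from a unimodular function that is constant on each $I_j$.
\item[(iii)] Under the condition of Theorem \ref{tdol}(c), $e^{iQ_t}\to1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $t\to+\infty$. For $t\to-\infty$ the argument is the same, with blocks to the left of the origin and with $r,\tilde r$ interchanged.

Take a large $l$ and put $m=1/l+\sum_{j\ge l}|V_j|^2$. Write $X\approx Y$ if for each $\eps>0$
$$
\lim_{l\to\infty}\limsup_{t\to\infty}|\{k\in K:|X-Y|>\eps\}|=0 .
$$
Cut $[l,\infty)$ into consecutive blocks $B$ of length $L=\lceil\sqrt t\,\rceil$. For $k\in I_j$, let $N(k)$ be the first endpoint of a block to the right of $t\omega'(j\delta)$, and put $G=G(k)=[l,N(k))$. The function $N(k)$ is monotone, and $|N(k)-n_t(k)|\lesssim1/\delta$.

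\emph{Step 1: the line $z=k+i\delta$.} By \eqref{line}, the function
$$
X(k)=\sum_B\big(|\Re g_B|+|\Re g_B^0|+|r_B|^2+|\tilde r_B|^2+|r^0_B|^2+|\tilde r^0_B|^2\big)(z)
$$
has integral $O(m)$ over $K$. Suppose that $X(k)\le\sqrt m$. Since $\delta L\ge1$ and $|\Im\sum_B\mu_j(z)|\lesssim\delta\sqrt{Lm}$, we have $|\tau_B(z)|\le\frac12$ for every block. If $G'$ is a union of initial blocks and $B$ is the next one, \eqref{cone} and \eqref{comp} give $|r_{G'\cup B}|\le|r_B|+\frac12|r_{G'}|$. Hence $\sum_{G'}|r_{G'}|^2\le4X$, and so $\sum|r_{G'}\tilde r_B|\lesssim X$. The same argument applies to \eqref{comp0}. Therefore, at the point $z$,
$$
e^{g_G}=\exp\Big(\sum_{B\subset G}g_B+O(X)\Big),\qquad g^0_G=\sum_{B\subset G}g^0_B+O(X).
$$
Put
\begin{equation}\label{gamma}
\gamma(k)=\exp\Big(-i\Im\sum_{B\subset G(k)}g_B^0(k+i\delta)\Big).
\end{equation}
Since $N(k)$ is monotone, Lemma \ref{lstop} applies. With $\eps=\sqrt m$ it shows that, outside a set of measure $O(\sqrt m)+2\delta$,
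\begin{equation}\label{good}
e^{-g_G(z)}=\gamma(k)+O(\sqrt m),\qquad e^{-g^0_G(z)}=\gamma(k)+O(\sqrt m).
\end{equation}
Call the points outside this set good.

\emph{Step 2: descent to the real axis.} Let $k\in I_j$ be good, and recall that $G$ is constant on $I_j$. By \eqref{herg}, $e^{-g_G}=f+O(m)$ in $\cR_0$, where $f=e^{-\cC\sigma}$ is analytic and bounded by $1$ in the upper half-plane. The Poisson kernel $P_z$ is at least $c/\delta$ on $I_j$, and
\begin{equation}\label{pois}
\int|f-f(z)|^2P_z=\int|f|^2P_z-|f(z)|^2\le1-|f(z)|^2\lesssim\sqrt m .
\end{equation}
Hence $\delta^{-1}\int_{I_j}|e^{-g_G(x)}-\gamma(k)|^2dx\lesssim\sqrt m$, and likewise for $g_G^0$. In particular, the values of $\gamma$ at two good points of $I_j$ differ by $O(m^{1/4})$. The intervals without good points have total length $O(\sqrt m)+2\delta$. Thus
\begin{equation}\label{bdry}
e^{-g_{G(k)}(k)}\approx e^{-g^0_{G(k)}(k)}\approx\gamma(k)\approx\gamma_*(k),
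\end{equation}
where $\gamma_*$ is unimodular and constant on each $I_j$.

\emph{Step 3: passage to $n=n_t(k)$.} Since $|\gamma|=1$, \eqref{bdry} gives $P_{l,N(k)}\approx\diag(\gamma,\bar\gamma)$ and, by \eqref{pos}, $r^0_G(k)\approx0$. The sum of $|V_j|$ between $N(k)$ and $n$ tends to zero in measure by \eqref{eta}. Using (P1) and \eqref{comp0}, we get
\begin{equation}\label{step3}
P_{l,n}\approx\diag(\gamma,\bar\gamma),\qquad e^{-g^0_{[l,n)}}\approx\gamma,\qquad \tilde r^0_{[l,n)}\approx0 .
\end{equation}
The functions $r^0_{[0,l)}$ are bounded in $L^2(K)$. So \eqref{comp0} and Proposition \ref{plim} give $Q_t\approx-\Im g^0_{[l,n)}$, and hence $e^{iQ_t}\approx\gamma$. Consequently
$$
\tilde\cZ_n=P_{l,n}\tilde\cZ_l\approx e^{iQ_t\sigma_3}\cZ_+ .
$$
The two ends of this relation do not depend on $l$, so (i) follows. For $k\in I_j$,
$$
|\Theta_t(k)-\Theta_t(j\delta)|\lesssim\eta_t(k)+\delta\sum_{0\le n\le Ct}|V_n| .
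$$
Together with $e^{iQ_t}\approx\gamma_*$ this gives (ii).

For (iii) we estimate the sum in \eqref{gamma}. The blocks to the left of $t\min_K\omega'$ belong to $G(k)$ for every $k$. By \eqref{herg} they contribute $\cC\sigma(k+i\delta)+O(m)$ with $\|\sigma\|\lesssim m$, which is $\approx0$. The other blocks that occur lie in $[ct,Ct]$. By \eqref{herg}, $\int_K|g_B^0(k+i\delta)|\,dk\lesssim m_B\log t$. So their contribution has $L^1$ norm $O(\log t\sum_{ct\le n\le Ct}|V_n|^2)=o(1)$. Thus $\gamma\approx1$.
\end{proof}

\section{From the scattering representation to the wave operators}\label{s5}

For $0<k<\pi$ a generalized eigenvector is determined by $Z_0$. Put $Z^\pm=\cZ_\pm Z_0$. We define four solutions by
\begin{align*}
\psi_+(\cdot,k)&:\ Z_1^+=1,\ Z_2^-=0; & \psi_+(\cdot,-k)&:\ Z_1^+=0,\ Z_2^-=1;\\
\psi_-(\cdot,k)&:\ Z_1^-=1,\ Z_2^+=0; & \psi_-(\cdot,-k)&:\ Z_1^-=0,\ Z_2^+=1.
\end{align*}
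Since $\cZ_+\cZ_-^{-1}\in SU(1,1)$, these conditions have unique solutions, which depend continuously on $\cZ_\pm$. By Proposition \ref{plim} and (P3), \eqref{asym} holds in measure. Here $|T_\pm|^2+|R_\pm|^2=1$, and $|T_\pm|$ is even in $k$.

\begin{lemma}
$\cF_\pm$ extends to a contraction, and $\cF_\pm U(t)=U_0(t)\cF_\pm$.
\end{lemma}

\begin{proof}
First let $V$ have finite support. Take a smooth $h$ with compact support in $(-\pi,0)\cup(0,\pi)$, and put $u=\int\psi_\pm(\cdot,k)h(k)\frac{dk}{2\pi}$. Then $u\in l^2$ and $U(t)u=\int\psi_\pm e^{-it\omega}h\frac{dk}{2\pi}$. For large $|n|$, \eqref{asym} is exact, and $\Theta_1$ does not depend on $n$ on either side. As $t\to\pm\infty$, the terms with $R_\pm,T_\pm$ and the values at bounded $n$ vanish by nonstationary phase. The remaining term has norm tending to $\|h\|$. So $\|u\|=\|h\|$, and by duality $\|\cF_\pm\|\le1$.

In general, truncate $V$ to $[-N,N)$. By Proposition \ref{plim} the corresponding solutions converge to $\psi_\pm(n,\cdot)$ in measure for each $n$. Fatou's lemma gives $\|\cF_\pm u\|\le\|u\|$ for finitely supported $u$. The intertwining relation follows from the eigenvalue equation.
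\end{proof}

We treat $t\to+\infty$ and $k>0$, and write $\cF=\cF_+$. The other three cases differ only in which component of $Z_n$, and which sign in Proposition \ref{ptraj}, is used. Take $K$ so short that $\lambda'\neq0$ on $K$ in (P4). Fix $b\in C_0^\infty(0,1)$ with $0\le b\le1$, and define wave packets $u_j$ by
$$
\hat u_j(k)=e^{-it\omega(k)}b(k/\delta-j),\qquad I_j\subset K .
$$

\begin{lemma}\label{lpack}
Let $u=\sum d_ju_j$, where $|d_j|\le1$ may depend on $t$. Let $Z=Z_{n_t(k)}(k)$ be the vector (P3) of the solution $\psi_+(\cdot,k)$. Then $\cF u-\bar Z_1\hat u\to0$ in measure on $K$.
\end{lemma}

\begin{proof}
Put $n_j=t\omega'(j\delta)$ and $\lambda_j=\lambda(j\delta)$. Substitute $k=(j+x)\delta$ in the inversion formula. Up to a constant, the phase is $\delta(n-n_j)x$ plus a function of $x$ with bounded derivatives. Integration by parts gives
\begin{equation}\label{decay}
|u_j(n)|\lesssim\delta(1+\delta|n-n_j|)^{-4}.
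\end{equation}
The points $n_j$ are $c/\delta$-separated, so $\sum_j|u_j(n)|\lesssim\delta$. The functions $\hat u_j$ have disjoint supports, on which $|\lambda-\lambda_j|\lesssim\delta$. By (P4), for all $|d_j'|\le1$,
\begin{equation}\label{quasi}
\Big\|\sum d'_j(H-\lambda_j)u_j\Big\|\lesssim\delta .
\end{equation}
Since
$$
(e^{i\xi(H-\lambda_j)}-1)u_j=i\int_0^\xi e^{i\xi'H}e^{-i\xi'\lambda_j}(H-\lambda_j)u_j\,d\xi',
$$
\eqref{quasi} implies $\|\sum d_j(e^{i\xi(H-\lambda_j)}-1)u_j\|\lesssim|\xi|\delta$.

Take $\varphi\in C_0^\infty(\bbR)$ equal to $1$ on $[-1,1]$, and a large $R$. Put $\varphi_j(\lambda)=\varphi(\frac{\lambda-\lambda_j}{R\delta})$. Writing $\varphi$ as a Fourier integral, we obtain
$$
\Big\|u-\sum d_j\varphi_j(H)u_j\Big\|\lesssim1/R .
$$
Let $u_j'$ be the restriction of $u_j$ to $|n-n_j|\le R/\delta$. By \eqref{decay},
$$
\|u_j\|_1\lesssim1,\qquad\|u_j-u_j'\|_1\lesssim R^{-3},\qquad \|u_j-u_j'\|_2^2\lesssim\delta R^{-7}.
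$$
There are $O(1/\delta)$ indices $j$. For each $k\in K$ only $O(R)$ of the numbers $\varphi_j(\lambda(k))$ are nonzero, and for these $|k-j\delta|\lesssim R\delta$. Since $\cF$ is an intertwining contraction,
\begin{equation}\label{loc}
\Big\|\cF u-\sum d_j\varphi_j(\lambda)\cF u_j'\Big\|_{L^2(K)}\lesssim1/R .
\end{equation}

At a given $k$, the sum in \eqref{loc} involves only sites with $|n-n_t(k)|\le CR/\delta$. Define $\eta_t$ by \eqref{eta} for this window. If $\eta_t(k)\le1$, then $Z_n=Z+O(\eta_t|Z|)$ in the window, by (P1). By (P3), and since $\hat u_j(-k)=0$,
$$
\cF u'_j(k)=\bar Z_1\hat u_j(k)+O\big((\eta_t+R^{-3})|Z|\big).
$$
For large $R$ we have $\varphi_j(\lambda)=1$ on $I_j$. Hence the sum in \eqref{loc} equals
$$
\bar Z_1\hat u(k)+O\big((R\eta_t+R^{-2})|Z|\big).
$$
By Proposition \ref{ptraj}(i), $Z$ is bounded in measure. Let $t\to\infty$ and then $R\to\infty$.
\end{proof}

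\begin{proof}[Proof of Theorem \ref{tmain}]
Let $h$ be smooth and supported inside $K$, with $|h|\le1$. By Proposition \ref{ptraj}(ii),
$$
e^{i(\Theta_t+Q_t)}h=\sum d_j\ind_{I_j}+o(1)\quad\text{in }L^2,\qquad|d_j|\le1 .
$$
So $u=\sum d_ju_j$ differs from $U_0(t)e^{i(\Theta_t+Q_t)}h$ in norm by $O(\eps)+o(1)$, where $\eps=\|1-b\|_{L^2(0,1)}$. By Proposition \ref{ptraj}(i), $Z_1-e^{i(\Theta_t+Q_t)}\to0$ in measure. By Lemma \ref{lpack}, $\cF u-e^{-i(\Theta_t+Q_t)}\hat u\to0$ in measure on $K$. This difference is bounded in $L^2$, so it tends to zero in $L^1(K)$. Therefore
$$
\langle W_th,\cF^*h\rangle=\langle e^{it\omega}\cF u,h\rangle+O(\eps)+o(1)=\|h\|^2+O(\eps)+o(1).
$$
Here $\eps$ is arbitrarily small, $\|W_th\|=\|h\|$, and $\|\cF^*h\|\le\|h\|$. It follows that $W_th\to\cF^*h$. Such functions $h$, together with their analogues for $k<0$, span a dense set. This proves the strong convergence.

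Thus $\cF^*$ is an intertwining isometry. Its range is a reducing subspace on which the operator is absolutely continuous, with multiplicity two a.e.\ on the free spectrum. By (P5), this range is the whole absolutely continuous subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tstat}]
It remains to pass from convergence in measure to convergence in $L^2$ in \eqref{asym}. Let $f_n$ be the main term. It is uniformly bounded. Also $\|f_n\|\to1$. Indeed, the squares of the individual terms integrate to $1$, because $|R_\pm(k)|^2+|T_\pm(-k)|^2=1$. The cross term tends to zero: approximate $R_\pm$ by smooth functions supported away from $0,\pm\pi$, and integrate by parts, using that the $k$-derivatives of $\Theta_1(n,k)$ are $o(|n|)$ locally uniformly.

Next, $\|\psi_\pm(n,\cdot)\|\le1$, since $\cF_\pm$ is a contraction. So $\psi_\pm-f_n\to0$ in $L^1$, and
$$
\|\psi_\pm-f_n\|^2=\|\psi_\pm\|^2-\|f_n\|^2-2\Re\langle\psi_\pm-f_n,f_n\rangle\le o(1).\qedhere
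$$
\end{proof}

\section{When can the quadratic phase be omitted?}\label{s6}

\begin{proof}[Proof of Theorem \ref{tdol}]
We have $\|W_t^1h-W_th\|=\|(e^{-iQ_t}-1)h\|$. Fix $K$ and $\eps>0$, and put
$$
K_n=\{k\in K:|\Theta_2(n,k)-\Theta_2(+\infty,k)|>\eps\}.
$$
Then $|K_n|\to0$. For given $k\in K$ and $n$, there are $O(1)$ times $t$ with $n_t(k)=n$. Hence
$$
\sum_{0<t\le N}|\{k\in K:|Q_t(k)|>\eps\}|\lesssim\sum_{0\le n\le CN}|K_n|=o(N).
$$
The other signs of $t$ and $k$ are treated in the same way, and (a) follows. By (a), the only possible strong limit of $W^1_t$ is $\cF_\pm^*$. This gives (b). Part (c) is Proposition \ref{ptraj}(iii).
\end{proof}

We now construct the example. Let $K=[\frac12,1]$, so that $\omega''>0$ on $K$. Fix $\eps>0$, and let $N$ run over all sufficiently large numbers of the form $2^{2^p}$. Put
$$
t=t_N=C_0N^3,\qquad k_j=\frac12+\frac j{2N},\qquad \kappa=\frac{\eps}{\sqrt{N^3\log N}} .
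$$
The integer $C_0$ is chosen so that $n_t(k_{j+1})-n_t(k_j)\ge2N^2$. For $0\le j<N$, let $\Pi_j$ consist of the $N^2$ consecutive integers starting at $n_t(k_j)$. Define
\begin{equation}\label{v}
v_n=\kappa\cos(2k_jn),\qquad n\in\Pi_j,
\end{equation}
and $v_n=0$ at all other sites. The groups of intervals with different $N$ are disjoint. We have $|v_n|\lesssim\eps(n\log n)^{-1/2}$ and $\sum v_n^2\le\sum_N\eps^2/\log N<\infty$.

Let $\cG$ be the linear space of real sequences of the form $d_{n+1}-d_n+d'_n$ with $d\in l^2$ and $d'\in l^1$. Their sums converge. We have $v\in\cG$. To see this, put
\begin{equation}\label{d}
d_n=\frac{\kappa\sin(k_j(2n-1))}{2\sin k_j},\qquad n\in\Pi_j,
\end{equation}
and $d_n=0$ elsewhere. Then $v_n=d_{n+1}-d_n$ except at two sites for each $\Pi_j$, where the error is $O(\kappa)$, and $\sum_NN\kappa<\infty$.

\begin{lemma}\label{lex}
If $\nu_n(k)=\nu(k)v_n$, then $Q_{t_N}\to-\eps^2|\nu|^2/4$ in measure on $K$.
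\end{lemma}

\begin{proof}
Put $D_j=|k-k_j|$. Outside a set of measure $o(1)$ we have $\min D_j\ge(N\sqrt{\log N})^{-1}$ and $k-\frac12\ge1/\log N$. For such $k$,
\begin{equation}\label{sums}
\sum\frac1{D_j}\lesssim N\log N,\quad \sum\frac1{D_j^2}\lesssim N^2\log N,\quad \sum_{k_j<k}\frac1{D_j}=(2+o(1))N\log N .
\end{equation}
Let $\Pi=[n_0,n_1)$ be an initial segment of $\Pi_j$. Summing geometric progressions, we find $|r^0_\Pi|=|\tilde r^0_\Pi|\lesssim\kappa/D_j$ and
$$
\sum_{n_0\le n<n'}v_ne^{2ik(n'-n)}=\frac{i\kappa\,e^{2ik_jn'}}{4(k-k_j)}+C_je^{2ikn'}+O(\kappa),
$$
where $C_j=O(\kappa/D_j)$ does not depend on $n'$. Multiply by $v_{n'}$ and sum over $n'\in\Pi$. The result is
$$
g^0_\Pi(k)=|\nu|^2\frac{i\kappa^2|\Pi|}{8(k-k_j)}+O\Big(\frac{\kappa^2}{D_j^2}+\kappa^2N^2\Big).
$$

Put $l=n_t(k_0)$ and $n=n_t(k)$. The interval $[l,n)$ contains all $\Pi_j$ with $k_j<k$, the last one possibly in part, and meets no others. By \eqref{sums}, $|\tilde r^0_{[l,n)}|\lesssim\kappa N\log N\to0$. The cross terms between different $\Pi_j$ add up to $O((\kappa N\log N)^2)$. The error terms above add up to $O(1/\log N)$. The main term of the last segment is $O(1/\sqrt{\log N})$. Therefore
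$$
g^0_{[l,n)}(k)=\frac i8|\nu|^2\kappa^2N^2\cdot2N\log N+o(1)=\frac i4\eps^2|\nu|^2+o(1).
$$
By \eqref{comp0}, \eqref{line} and Proposition \ref{plim}, $Q_t+\Im g^0_{[l,n)}\to0$ in measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tex}]
Take $a_n=a+v_n$, with $\eps$ decreased by a constant factor. Then $|\nu|^2=(\rho s)^{-2}$ is analytic and not constant. By Lemma \ref{lex}, $e^{iQ_t}$ does not tend to $1$ in measure. Since $\sum v_n$ converges, Theorem \ref{tdol}(b) shows that $\fA^t\fA_a^{-t}$ has no strong limit. We check that $\fA\in\fA_{SB}(E)$ in the next section.
\end{proof}

\begin{remark}
No modifier $\Psi_t$ that is linear in $V$ gives complete wave operators for all $V\in l^2$. Otherwise, apply Theorem \ref{tmain} to the perturbations $v$ and $-v$, which have the same $Q_t$. Both $e^{i(\pm(\Psi_t-\Theta_t)-Q_t)}$ would converge in measure, and so would $e^{2iQ_t}$. By Theorem \ref{tdol}(a) the limit would be $1$, contrary to Lemma \ref{lex}.
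\end{remark}

\section{The Szeg\H o over Blaschke class}\label{s7}

\begin{proof}[Proof of Proposition \ref{pSB}]
By the reflection $a_n\mapsto-\bar a_{-n-2}$ it is enough to consider $n\ge0$. Let $\theta^{(n)}(v)$ be the Schur function with parameters $a_n,a_{n+1},\dots$. We use two facts from \cite[Theorem 5.8, Lemma 7.2, Theorem 7.5]{PVY} about the functions $L_n=L_\varkappa(n,\cdot)$ defined there. They are analytic and nonzero near $v=0$, and satisfy
$$
(1-\bar a_n\theta^{(n)})L_n=\rho_nb_{\bar\varkappa}L_{n+1},
$$
where the Blaschke factor $b_{\bar\varkappa}$ depends only on $E$. They also converge, uniformly near $v=0$, to the nonvanishing function that equals $L_n$ for all $n$ in the case of constant coefficients.

The Schur algorithm gives $1-\bar a_n\theta^{(n)}=\rho_n^2/(1+v\bar a_n\theta^{(n+1)})$. Hence the product of the functions
$$
\frac{\rho_n}{b_{\bar\varkappa}(1+v\bar a_n\theta^{(n+1)})}
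$$
converges near $v=0$, and its factors equal $1$ when $a_n\equiv a$. Taking the value and the logarithmic derivative at $v=0$, we see that the series
\begin{equation}\label{two}
\sum\log(\rho_n/\rho),\qquad\sum(\bar a_na_{n+1}-a^2)
\end{equation}
converge. As in the sum rules of \cite{KS,GNR}, a combination of them is positive:
\begin{multline*}
-2\rho^2\log\frac{\rho_n}\rho-\Re(\bar a_na_{n+1}-a^2)\\
=\frac{|a_{n+1}-a_n|^2}2+\rho^2\Big(\frac{\rho_n^2}{\rho^2}-1-\log\frac{\rho_n^2}{\rho^2}\Big)+\frac{|a_n|^2-|a_{n+1}|^2}2 .
\end{multline*}
The last term telescopes, and the middle one is at least $c(|a_n|-a)^2$. So $V\in l^2$. Up to summable terms, $\log(\rho_n/\rho)=-a\alpha_n/\rho^2$ and $\Im(\bar a_na_{n+1})=2a^2\beta_n$. Hence \eqref{two} shows that $\sum V_n$ converges.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{tex}]
Let $\sigma_+$ be the measure with Verblunsky coefficients $a_0,a_1,\dots$. Its lift under $w\mapsto w^2$ has coefficients $0,a_0,0,a_1,\dots$. By the Geronimus relations \cite[Section 13.1]{S}, the image of this lift under $x=w+1/w$ is the spectral measure of a Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt{(1-a_{n-1})(1+a_n)}$, $n\ge1$, apart from the first one. Divide this matrix by $\rho$, and call the result $J$ and its entries $p_n$. Then $p-1\in\cG$, and the essential spectrum $[-2,2]$ of $J$ corresponds to $E$.

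With $p_0=0$ we have
$$
\langle(2-J)u,u\rangle=\sum_{n\ge1}p_n|u_n-u_{n-1}|^2+\sum_{n\ge0}(2-p_n-p_{n+1})|u_n|^2 .
$$
The last coefficient belongs to $\cG$. For $d\in l^2$ and any $\eps'>0$,
$$
\Big|\sum d_n(|u_n|^2-|u_{n-1}|^2)\Big|\le\eps'\sum|u_n-u_{n-1}|^2+C_{\eps'}\sum d_n^2(|u_n|^2+|u_{n-1}|^2).
$$
Summation by parts therefore gives $2-J\ge c(2-J_0-q)$ with $c>0$ and a diagonal $q\in l^1$. By \cite{HS}, the eigenvalues $x_j$ of $J_0+q$ outside $[-2,2]$ satisfy $\sum(x_j^2-4)^{1/2}\le\sum|q_n|$. By the min--max principle and the symmetry of the spectrum, those of $J$ satisfy $\sum(|x_j|-2)^{1/2}<\infty$. Under this condition, $\limsup p_1\cdots p_n>0$ implies the Szeg\H o condition for $J$ \cite{KS}. Here the product converges to a positive limit. So $\sigma_+$ satisfies the Szeg\H o and Blaschke conditions on $E$.

The matrix $\fA$ is a finite rank perturbation of the sum of its two halves, and the left half has constant coefficients. Hence its eigenvalues outside $E$ satisfy the Blaschke condition. For $\theta=\theta^{(0)}$ we have $1-|\theta|^2=\sigma_+'|1-v\theta|^2$ on $E$, and $1-v\theta$ has bounded characteristic off $E$ by \cite[Theorem 5.1]{PVY}. Thus $\log(1-|\theta|^2)$ is integrable with respect to harmonic measure. By \cite[Remark 1.9]{PVY} this is the Szeg\H o condition for $\fA$.

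Since the left half has constant coefficients, there is no singular spectrum in the interior of $E$ \cite[Example 5.6]{PVY}. The endpoints are not eigenvalues, since at these points no nonzero solution is square summable on the left.
\end{proof}

\section{Jacobi matrices and Schr\"odinger operators}\label{s8}

\begin{proof}[Proof of Theorem \ref{tJS}]
We verify (P1)--(P5). In both cases $\fe(n,k)=e^{ikn}$, $U(t)=e^{-itH}$ with $H$ the operator itself, and $\lambda=\omega$. Then (P4) and (P5) are standard. Averages in $t$ become integrals.

\emph{Jacobi matrices.} After conjugation by $(-1)^n$, write
$$
(Ju)_n=-p_{n+1}u_{n+1}+q_nu_n-p_nu_{n-1},\qquad V_n=(p_{n+1}-1,q_n),\qquad\omega=-2\cos k .
$$
For $y_n=(u_n,p_nu_{n-1})$ take
$$
\Gamma_n=\begin{bmatrix}(q_n-\omega)/p_{n+1}&-1/p_{n+1}\\p_{n+1}&0\end{bmatrix},\quad
S=\begin{bmatrix}1&1\\e^{-ik}&e^{ik}\end{bmatrix},\quad[y,y]=2\Im(\bar y_1y_2).
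$$
One step increases the form by $2|y_1|^2\Im\omega$. So (P1)--(P3) hold with
$$
\mu_n=\frac{2(p_{n+1}-1)\cos k-q_n}{2\sin k},\qquad \nu_n=i\,\frac{2(p_{n+1}-1)e^{-ik}-q_n}{2\sin k}.
$$
For $p_{n+1}=1+v_n$ and $q_n=0$, Lemma \ref{lex} applies with $|\nu|^2=\sin^{-2}k$. Hence the wave operators for this matrix do not exist.

Now take the real Verblunsky coefficients $\gamma_{2n}=0$, $\gamma_{2n-1}=2d_n$, with $d$ from \eqref{d}. They are square summable, and $|\gamma_n|\lesssim\eps(n\log n)^{-1/2}$. The Szeg\H o map gives a measure on $[-2,2]$ that satisfies the Szeg\H o condition. Its Jacobi parameters are $q_n=0$ and
$$
p_{n+1}=\sqrt{(1-2d_n)(1+2d_{n+1})},\qquad n\ge1 .
$$
So $p_{n+1}-1-v_n\in l^1$. The direct sum of this matrix and a free left half is a trace class perturbation of the preceding example. By the Kato--Rosenblum theorem and the chain rule, its wave operators do not exist either.

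\emph{Schr\"odinger operators.} Here $k\in\bbR\setminus\{0\}$, $\omega=k^2$, and convergence in measure is local. Put $|V_n|=\|V\|_{L^2(n,n+1)}$. Let $\Gamma_n$ be the transfer matrix of $y=(f,f')$ over $[n,n+1]$, and take
$$
S=\begin{bmatrix}1&1\\ik&-ik\end{bmatrix},\qquad[y,y]=-2\Im(\bar y_1y_2).
$$
The derivative of the form along a solution is $2|f|^2\Im k^2$, which gives (P2). Variation of constants gives (P1) with
$$
\mu_n=-\frac1{2k}\int_0^1V(n+x)\,dx,\qquad\nu_n=\frac1{2ik}\int_0^1V(n+x)e^{-2ikx}dx .
$$
Sections \ref{s3} and \ref{s4} apply unchanged. In Section \ref{s5}, sums over sites become integrals, and the intertwining relation is checked on the core $C_0^\infty(\bbR)$. Property (P3) holds on $[n,n+1]$ with an error $O(|V_n||Z_n|)$. This error is absorbed by the term $O(\eta_t|Z|)$ in Lemma \ref{lpack}.

It remains to compare \eqref{schr} with \eqref{theta}. At integer points the two functions $\Theta_1$ coincide. The two functions $\Theta_2$ differ by a partial sum of a series with terms $O(|V_j|^2)$, whose total cancels in $Q_t$. Passing from $n=n_t(k)$ to $2kt$ changes the phases by $O(|V_n|(1+|r^0_{B(n)}|))$. This tends to zero in measure by \eqref{line} and \eqref{step3}. So the two modifiers are equivalent.

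Finally, let $V=v_n$ on $[n,n+1)$. Then $V\in L^2$ and $\int_0^xV$ converges. Lemma \ref{lex} applies with $|\nu|^2=\sin^2k/(4k^4)$. Hence neither the usual nor Dollard's wave operators exist.
\end{proof}

\end{document}
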